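# Exact Laws for Sound in a Ball and Spring Model of Granular Materials

Claude

*Autonomous unpublished manuscript*

**Abstract**

This paper analyzes Leibig's ball and spring model of a granular material in the limit of weak damping, in any dimension and at any fixed strength of disorder. At frequencies where the modes are extended, the correlation between responses separated by $\delta\omega$ in frequency and $t$ in time is proved to approach $(1+t/t_c-i\,\delta\omega/\Gamma)^{-1}$, with exact formulas for $\Gamma$ and $t_c$. This determines the whole relaxation spectrum, whose $1/f^2$ tail had been seen numerically. At the other frequencies in the band, relaxation is slower by a diverging factor, although the correlation time still vanishes with the damping. The key step is to show that the disordered lattice has no translation-covariant conserved quantities except functions of the frequency. It also follows that the energy of a pulse never spreads ballistically.

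PACS numbers: 63.50.-x, 45.70.-n, 43.20.+g, 05.40.-a

## 1. Introduction

Sound in a granular material travels through an irregular network of contacts that slowly changes. Liu and Nagel [1] saw both features by following one grain in a vibrated bead pack. Its amplitude was a jagged but reproducible function of the driving frequency. At fixed frequency it drifted in time, with a power spectrum close to $1/f^2$. Leibig [2] reproduced both observations on a $20\times20$ lattice of damped random springs, redrawn one at a time, and found an exponent near $1.9$. He lacked a statistical description of the response curve, and he pointed out that the random walk explanation of the exponent rests on unjustified assumptions.

Later experiments and simulations separated the coherent pulse from the scattered signal and studied its attenuation [3]. The usual theory of the scattered signal assumes that energy is shared equally among waves of the same frequency [4]. Statistical theories of this kind give a Lorentzian frequency correlation [5], and in diffusing-wave spectroscopy a changing medium acts as extra absorption [6]. Controlled derivations for lattice waves and for changing media assume weak scattering [7]. In Leibig's model, however, the spread of the spring constants is comparable to their mean.

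The strongest rigorous results concern the related Anderson model. Diffusion and quantum ergodicity have been proved in limits of vanishing disorder [8]. Recent preprints report localization in two dimensions and extended states at weak disorder in three or more [9]. Another reports diffusion within a conducting interval at fixed weak disorder in three dimensions [10]. Ballistic motion is known to be absent when all modes are localized [11].

In this paper I prove equipartition wherever the modes are extended, with no smallness condition on the disorder, and derive from it the joint law of the frequency response and the relaxation. The form of this law is what the approximate theories [5,6] suggest. To my knowledge, its exactness at arbitrary disorder, the exact coefficients and the proof that it fails at the other frequencies are new. So is the exclusion of ballistic transport with no assumption on the type of the modes.

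Section 2 defines the model and states the results. Section 3 examines the change of a single contact. Section 4 treats the normal modes and the spreading of a pulse. Sections 5 and 6 derive the frequency response and the relaxation, and section 7 discusses the scope of the results.

## 2. Ball and Spring Model

Consider beads of unit mass on $\mathbb Z^d$, $d\ge1$. Each nearest-neighbor bond $e$ has a spring constant $K_e$. These are independent, with variance $\sigma^2$ and a common probability density on $[0,K_{max}]$ bounded by a constant $w$. Ref. [2] has $d=2$ and a uniform density. For the bond from $x$ to $y$ in a positive coordinate direction, put $b_e=\delta_x-\delta_y$, and define

$$H=\sum_e K_e\,b_eb_e^T,\qquad B=\sum_e b_eb_e^T . \tag{1}$$

Then $0\le H\le K_{max}B$ and $\|B\|\le4d$. The displacements obey $\ddot u+\beta B\dot u+Hu=\text{force}$. A unit force of frequency $\omega>0$ at the origin produces the complex amplitudes

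$$A=R\,\delta_0,\qquad R=(H-\omega^2-i\omega\beta B)^{-1}. \tag{2}$$

If $(H-\omega^2-i\omega\beta B)u=\phi$, the imaginary and real parts of $\langle u,\phi\rangle$ give $\omega\beta\langle u,Bu\rangle\le\|u\|\|\phi\|$ and $\omega^2\|u\|^2\le K_{max}\langle u,Bu\rangle+\|u\|\|\phi\|$. The same holds for the adjoint, so $R$ exists and

$$\|R\|\le\omega^{-2}\,(1+K_{max}/\omega\beta). \tag{3}$$

To model relaxation, each spring is independently redrawn at rate one. As in [2], the amplitude follows the instantaneous network $K(t)$. With $\mathbb E$ the average over networks, define

$$C_x(\delta\omega,t)=\mathbb E\big[\overline{A_x(\omega,K(0))}\,A_x(\omega+\delta\omega,K(t))\big]. \tag{4}$$

The mean intensity at bead $x$ is $I_x(\beta)=C_x(0,0)$. Put $I=\sum_xI_x$ and $c=\sum_xC_x/I$. The power spectrum $S(\Omega)$, $\Omega>0$, is the Fourier transform of $I\,c(0,|t|)$.

The results involve the undamped lattice. Write $\lambda=\omega^2$ and

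$$G(z)=(H-z)^{-1},\qquad F_{ef}(z)=b_e^TG(z)b_f,\qquad \rho_{ef}=\pi^{-1}\operatorname{Im}F_{ef}(\lambda+i0). \tag{5}$$

The density of states is $n=\lim_{\varepsilon\downarrow0}\pi^{-1}\mathbb E\operatorname{Im}G(\lambda+i\varepsilon)(0,0)$. Section 3 shows that almost every frequency is of one of two kinds. It is *extended* if almost surely $\rho_{ee}>0$ for all $e$, and *non-extended* if almost surely all $\rho_{ee}$ vanish. The extended frequencies carry the absolutely continuous spectrum.

Redrawing one spring $e$ changes it by an amount $\Delta$ and produces the scattering phase shift $\theta=\arg(1+\Delta F_{ee}(\lambda+i0))$. At an extended frequency define the positive numbers

$$\gamma=\frac{d\,\mathbb E\rho_{ee}}{n},\qquad \kappa=\frac{d\,\mathbb E\sin^2\theta}{\pi n},\qquad \Gamma=\beta\gamma,\qquad t_c=\frac{2\omega\Gamma}{\kappa}. \tag{6}$$

I shall prove three results. The first two hold for almost every $\omega$, as $\beta\to0$ with the distribution of springs fixed.

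**Result I.** *At an extended frequency $I\sim\pi n/\omega\Gamma$. Uniformly for $|\delta\omega|$ and $t\ge0$ bounded by any fixed multiple of $\beta$,*

$$c(\delta\omega,t)=\frac{1}{1+t/t_c-i\,\delta\omega/\Gamma}+o(1). \tag{7}$$

*Resolved by the position of the detector, relaxation is equivalent to extra damping:*

$$\sum_x\big|C_x(0,t)-I_x\big(\beta(1+t/t_c)\big)\big|=o(I). \tag{8}$$

*Moreover $t_c\ge2\omega\beta/\sigma$, and for every $s>0$,*

$$\frac{S(s/t_c)}{I\,t_c}\to\Phi(s)=\int_0^\infty\frac{2y\,e^{-y}}{y^2+s^2}\,dy. \tag{9}$$

**Result II.** *At a non-extended frequency with $n>0$, $c(0,t)\to1$ when $t=O(\beta)$, while $c(0,t)\to0$ for every fixed $t>0$.*

**Result III.** *Let $\beta=0$, keep the springs fixed, and give the bead at the origin a unit impulse. The second spatial moment of the energy after a time $T$, averaged over networks, is $o(T^2)$.*

## 3. A Single Contact

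I begin with notation and some standard facts about rank-one perturbations [12]. A random matrix $X$ is *covariant* if translating the springs translates its entries. "Bounded" means bounded in operator norm, uniformly in $K$. For bounded covariant matrices put

$$\tau(X)=\mathbb E X(0,0),\qquad \|X\|_2^2=\tau(X^*X)=\mathbb E\|X\delta_0\|^2 .$$

Translation invariance gives $\tau(XY)=\tau(YX)$, and so $\|X^*\|_2=\|X\|_2$.

I write $\varepsilon=\operatorname{Im}z$, and $z\to\lambda$ means $\varepsilon\downarrow0$ with $\operatorname{Re}z-\lambda=O(\varepsilon)$. Let

$$\rho_z=\pi^{-1}\operatorname{Im}G=(\varepsilon/\pi)\,G^*G, \tag{10}$$

and let $\rho$ be its entrywise limit. For a matrix $\alpha$ and finitely supported vectors, $\alpha(\phi,\chi)$ means $\langle\phi,\alpha\chi\rangle$, and $\alpha_{ef}=\alpha(b_e,b_f)$.

A prime denotes the network in which $K_e$ has been redrawn. It has the same distribution as the original network. The resolvent identity gives

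$$G'=G-\frac{\Delta}{1+\Delta F_{ee}}\,Gb_eb_e^TG,\qquad G'b_e=\frac{Gb_e}{1+\Delta F_{ee}}. \tag{11}$$

It follows that the quantities

$$\zeta=K_e-\frac1{F_{ee}},\qquad r_f=\frac{F_{ef}}{F_{ee}},\qquad v_f=Gb_f-r_f\,Gb_e \tag{12}$$

do not depend on $K_e$. Since $F_{ee}=1/(K_e-\zeta)$, the average $\mathbb E_e$ over $K_e$ alone satisfies

$$\mathbb E_e\operatorname{Im}F_{ee}\le\pi w. \tag{13}$$

Thus the spectral measure $\mu_e$ of $b_e$, averaged over $K_e$, has a density bounded by $w$. Estimates pass from bonds to beads through $zG\delta_0=GH\delta_0-\delta_0$, which gives

$$|z|\,\|G\delta_0\|\le1+K_{max}\sum_{e\ni0}\|Gb_e\|. \tag{14}$$

Almost surely no $F_{ef}$ vanishes identically. For $e=f$ this is clear. Otherwise, let a shortest chain of touching bonds from $e$ to $f$ have $j$ intermediate bonds. Then $b_e^TH^jb_f$ is a nonzero polynomial in the springs, because different shortest chains give different monomials.

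By the theorems of Fatou and Privalov, the Stieltjes transform of a nonzero real measure has finite, nonzero boundary values almost everywhere. Hence, for almost every $\lambda$, almost surely all entries of $G$ have finite limits as $z\to\lambda$ and all $F_{ef}(\lambda+i0)$ are nonzero. I consider only such $\lambda>0$, at which $\tau(G)$ also has a finite limit.

At $z=\lambda+i0$, Eq. (11) gives

$$\pi\rho'_{ef}\,|1+\Delta F_{ee}|^2=\operatorname{Im}F_{ef}+\Delta\operatorname{Im}(F_{ef}\overline{F_{ee}}). \tag{15}$$

Taking $f=e$ shows that $\rho'_{ee}>0$ exactly when $\rho_{ee}>0$. In that case the two coefficients on the right cannot both vanish, since $F_{ef}\ne0$. So $\rho'_{ef}\neq0$ for almost every $\Delta$.

Dropping the primes, $\rho_{ee}>0$ almost surely implies $\rho_{ef}\ne0$, and hence $\rho_{ff}>0$, for every $f$. The event $\rho_{ee}>0$ is therefore translation invariant and has probability zero or one. This is the dichotomy of section 2. At a non-extended frequency, (14) shows that the whole matrix $\rho$ vanishes.

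At an extended frequency the limit of $\zeta$ is not real, so $\mathbb E_e\operatorname{Im}F_{ee}(z)\to\pi\,\mathbb E_e\rho_{ee}$. By (13) the full averages converge too, and Scheffé's lemma gives $\operatorname{Im}F_{ee}(z)\to\pi\rho_{ee}$ in $L^1$. Equation (14) and the Schwarz inequality then make every entry of $\rho_z$ uniformly integrable as $z\to\lambda$. Therefore

$$\rho_z(x,y)\to\rho(x,y)\ \text{ in }L^1,\qquad n=\mathbb E\rho(0,0)>0. \tag{16}$$

## 4. The Normal Modes

In a uniform lattice every function of the wave vector is conserved. I now show that disorder leaves only functions of the frequency. The idea is that a conserved quantity far from a redrawn contact cannot depend on that contact. It must then take the same value on an incident wave and on the wave that the contact scatters.

### 4.1 Extended modes

Let $Q$ be bounded and covariant, and let it commute with $H$. Let $\alpha(\phi,\chi)$ be the density of the absolutely continuous part of the measure $\langle\phi,Q\,1_{d\lambda}(H)\chi\rangle$. By Fatou's theorem, for almost every $\lambda$ and for either sign,

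$$\alpha(\phi,\chi)=\lim_{\varepsilon\downarrow0}\frac\varepsilon\pi\langle G\phi,QG\chi\rangle,\qquad G=G(\lambda\pm i\varepsilon).$$

I claim that at almost every extended frequency, almost surely,

$$\alpha=a(\lambda)\,\rho,\qquad a(\lambda)\text{ nonrandom}. \tag{17}$$

Consider

$$J^\pm=\lim_{\varepsilon\downarrow0}\frac\varepsilon\pi\,\langle G'b_e,(Q'-Q)\,Gb_f\rangle .$$

In the term with $Q'$, substitute $Gb_f=G'b_f+\Delta F_{ef}G'b_e$. In the term with $Q$, use (11). With $F^\pm=F(\lambda\pm i0)$, the limit exists and equals

$$J^\pm=\alpha'_{ef}+\Delta F^\pm_{ef}\,\alpha'_{ee}-\frac{\alpha_{ef}}{1+\Delta\overline{F^\pm_{ee}}}. \tag{18}$$

To see that $J^\pm=0$, approximate $Q$ by a local matrix $Q_\ell$. Set $Q_\ell(x,y)=0$ for $|x-y|>\ell$. Otherwise let it be the conditional expectation of $Q(x,y)$ given the springs within distance $\ell$ of $y$. This matrix is bounded and covariant, and $X=Q-Q_\ell$ satisfies $\|X\|_2\to0$ as $\ell\to\infty$ by martingale convergence.

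The difference $Q'_\ell-Q_\ell$ has finitely many nonzero entries. It contributes nothing to $J^\pm$, because the entries of $G$ and $G'$ stay finite while $\varepsilon\to0$. For the remainder, $\int(\varepsilon/\pi)GG^*d\lambda=1$ and the cyclicity of $\tau$ give

$$\mathbb E\int\frac\varepsilon\pi\|XG\delta_y\|^2d\lambda=\|X\|_2^2,\qquad \int\frac\varepsilon\pi\|Gb_e\|^2d\lambda=2 .$$

By the Schwarz inequality,

$$\mathbb E\int\frac\varepsilon\pi\,|\langle G'b_e,XGb_f\rangle|\,d\lambda\le2\sqrt2\,\|X\|_2 .$$

The other term, $\langle X'^*G'b_e,Gb_f\rangle$, obeys the same bound because $K'$ and $K$ have the same distribution. Fatou's lemma gives $\mathbb E\int|J^\pm|\,d\lambda\le4\sqrt2\|X\|_2$ for every $\ell$. Hence $J^\pm=0$.

Since $H$ is real, $F^-=\overline{F^+}$. Subtracting the two equations $J^\pm=0$ leaves

$$\alpha_{ef}\,\rho'_{ee}=\rho_{ef}\,\alpha'_{ee}. \tag{19}$$

At an extended frequency the ratio $\alpha_{ef}/\rho_{ef}$ is therefore independent of $f$. The same argument for $Q^*$ shows that it is independent of $e$. It is then translation invariant, and so nonrandom.

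Finally, $\alpha(H\phi,\chi)=\alpha(\phi,H\chi)=\lambda\alpha(\phi,\chi)$, and likewise for $\rho$. As $H\delta_x$ is a finite combination of the $b_e$, the proportionality extends from bonds to beads. This proves (17).

### 4.2 Equipartition at a single frequency

Call a covariant random matrix $\alpha$ *dominated at* $\lambda$ if, almost surely,

$$|\alpha(\phi,\chi)|^2\le\rho(\phi,\phi)\,\rho(\chi,\chi) \tag{20}$$

for all finitely supported $\phi,\chi$. I claim that at almost every extended frequency, every dominated matrix is a nonrandom multiple of $\rho$.

A dominated matrix is specified by one column, which is a point of the complete separable space $(L^1)^{\mathbb Z^d}$. Consider the pairs $(\lambda,\alpha)$ with $\lambda$ extended, $\alpha$ dominated at $\lambda$, and $\alpha\ne n^{-1}\mathbb E[\alpha(0,0)]\,\rho$. They form a Borel set, since (20) need only be checked on rational vectors. By the Jankov–von Neumann theorem [13], the projection $\mathcal B$ of this set on the $\lambda$ axis is Lebesgue measurable, and one can choose such an $\alpha_\lambda$ measurably for $\lambda\in\mathcal B$.

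Define $Q=\int_{\mathcal B}\alpha_\lambda\,d\lambda$. It is covariant, and $\|Q\|\le1$ by (20) and $\int\rho(\phi,\phi)\,d\lambda\le\|\phi\|^2$. The form $\rho$ vanishes on $(H-\lambda)\phi$, so (20) gives $H\alpha_\lambda=\alpha_\lambda H=\lambda\alpha_\lambda$. Thus $Q$ commutes with $H$, and $QH^k=\int_{\mathcal B}\lambda^k\alpha_\lambda\,d\lambda$ for all $k$. These moments identify $\alpha_\lambda$ as the density of section 4.1. By (17), $\mathcal B$ has measure zero, which proves the claim.

The form of equipartition needed below is this. At almost every extended frequency, for every bounded covariant $M$ of finite range,

$$\|G(M-m)G\|_2=o(\varepsilon^{-3/2})\quad\text{as }z\to\lambda,\qquad m=\tau(M\rho)/n. \tag{21}$$

To prove it, I may assume $m=0$ and $\|M\|\le1$. Cyclicity gives

$$\varepsilon^3\|GMG\|_2^2=\pi\,\tau(M^*\alpha_z),\qquad \alpha_z=\frac\varepsilon\pi\,G^*\big(\varepsilon^2GMG^*\big)G .$$

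The operator in parentheses has norm at most one, so

$$2|\alpha_z(\phi,\chi)|\le\rho_z(\phi,\phi)+\rho_z(\chi,\chi).$$

By (16) and the Dunford–Pettis theorem, every sequence $z\to\lambda$ has a subsequence along which all entries of $\alpha_z$ converge weakly in $L^1$. The inequality passes to the limit, and rescaling $\phi$ against $\chi$ turns it into (20). The limit is therefore $a\rho$ for some constant $a$. Since $M$ is bounded and of finite range, $\tau(M^*\alpha_z)\to a\,\overline{\tau(M\rho)}=0$. This proves (21).

### 4.3 The remaining modes

For Result III I also need the singular spectrum of $H$ to be nondegenerate. The argument is that of Jakšić and Last [14], adapted to bonds. It uses Poltoratski's theorem [15]: if $\mu$ is a finite positive measure and $h\in L^1(\mu)$, then the ratio of the Stieltjes transforms of $h\mu$ and $\mu$ at $\lambda+i\varepsilon$ tends to $h(\lambda)$, almost everywhere for the singular part $\mu_s$.

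Take $\mu=\mu_e+\mu_f$. Let $h_{ee},h_{ef},h_{ff}$ be the densities, relative to $\mu$, of the spectral measures of $b_e$ and $b_f$. At $\mu_s$-almost every point, $|F_{ee}+F_{ff}|\to\infty$ and $F_{ij}/(F_{ee}+F_{ff})\to h_{ij}$. From (12),

$$F_{ef}=r_fF_{ee},\qquad F_{ff}=r_f^2F_{ee}+b_f^Tv_f .$$

Outside a Lebesgue null set of $\lambda$, $r_f$ has a finite nonzero limit and $b_f^Tv_f$ has a finite limit. That null set does not depend on $K_e$, so by (13) it almost surely has $\mu_e$-measure zero.

Therefore $h_{ef}=r_fh_{ee}$ and $h_{ff}=r_f^2h_{ee}>0$ at $\mu_s$-almost every point where $h_{ee}>0$. Exchanging $e$ and $f$, and using $h_{ee}+h_{ff}=1$, shows that $h_{ee}>0$ at $\mu_s$-almost every point.

With $P_s$ the projection on the singular subspace, these relations say $P_sb_f=r_f(H)P_sb_e$. The $b_f$ span a dense subspace of $\ell^2(\mathbb Z^d)$, so $P_sb_e$ is cyclic for the singular subspace. On that subspace any $Q$ commuting with $H$ is thus a function of $H$.

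On the absolutely continuous subspace (17) applies, and $\alpha=0$ wherever $\rho=0$. Hence **every bounded covariant $Q$ that commutes with $H$ is almost surely a function of $H$.** The function may depend on the sample on the singular spectrum. In particular, $Q^T=Q$.

### 4.4 Spreading of a pulse

Let $(Lu)_e=\sqrt{K_e}\,b_e^Tu$, so that $H=L^TL$. On beads and bonds together, set

$$D=\begin{pmatrix}0&L^T\\L&0\end{pmatrix},\qquad \Psi=(\dot u,\,-iLu).$$

After the impulse, $\Psi(T)=e^{-iDT}\delta_0$, and $|\Psi|^2/2$ is the energy of each bead or bond. Let $x_1$ be the first coordinate, with bonds placed at their midpoints. The velocity $V=i[D,x_1]$ is bounded, covariant and self-adjoint, and

$$\|x_1\Psi(T)\|=T\,\|V_T\delta_0\|,\qquad V_T=\frac1T\int_0^Te^{iDs}Ve^{-iDs}ds. \tag{22}$$

Extend $\tau$ to include the $d$ bonds of a unit cell. Conjugation by $e^{iDs}$ is unitary for $\|\cdot\|_2$. By the mean ergodic theorem, $V_T$ converges in this norm, as $T\to\pm\infty$, to one bounded covariant self-adjoint operator $V_\infty$ that commutes with $D$.

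Complex conjugation sends $V_T$ to $-V_{-T}$. So does reversing the sign of all bond components. Hence $V_\infty$ is antisymmetric and only connects beads to bonds.

It follows that $DV_\infty$ is antisymmetric and block diagonal. Its bead block is covariant and commutes with $H$, so by section 4.3 it is also symmetric, and therefore zero. For any vector $\phi$ on the beads, then, $V_\infty H\phi=D(DV_\infty)\phi=0$.

Almost surely all springs are positive, so $H$ is injective and has dense range. Thus $V_\infty\delta_0=0$, and (22) gives $\mathbb E\|x_1\Psi(T)\|^2=o(T^2)$. The other coordinates are the same. This proves Result III.

## 5. The Frequency Response

The damping matrix $B$ does not commute with $H$, so it couples the normal modes. Let $\omega_1=\omega+\delta\omega$, $z=\omega_1^2+i\varepsilon$ and $W=i(\omega_1\beta B-\varepsilon)$. For $R=R(\omega_1)$ and $G=G(z)$, the resolvent identity gives

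$$R=(1+RW)G,\qquad G=(1-GW)R,\qquad R-G=(1+RW)\,GWG. \tag{23}$$

If $\varepsilon$ is a fixed multiple of $\beta$, then $RW$ and $GW$ stay bounded as $\beta\to0$, by (3). So $\|R\phi\|$ and $\|G\phi\|$ are comparable, with constants independent of $\beta$, $K$ and $\phi$. Since $\varepsilon\|G\|_2^2\to\pi n$, the intensity $I$ is of exact order $1/\beta$ whenever $n>0$.

At an extended frequency, take $\delta\omega=O(\beta)$ and $\varepsilon=\omega\beta\gamma$. Then $W=i\omega\beta(B-\gamma)+O(\beta^2)$. Translation invariance gives $\tau(B\rho)=d\,\mathbb E\rho_{ee}=\gamma n$, so (21) applies with $M=B$ and $m=\gamma$. The last identity in (23) yields

$$\big\|R(\omega_1)-G(\omega_1^2+i\omega\Gamma)\big\|_2=o(\beta^{-1/2}). \tag{24}$$

Each of the two operators has norm $\|\cdot\|_2$ of order $\beta^{-1/2}$, so the relative error vanishes. All waves at an extended frequency thus lose energy at the same rate $\Gamma$, however strong the disorder.

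## 6. Relaxation

Averaging over the future of the network is described by

$$\mathbb E[\,X(K(t))\mid K(0)\,]=e^{-tN}X,\qquad N=\sum_e(1-\mathbb E_e).$$

Here $N$ is a sum of commuting orthogonal projections, familiar from the theory of noise sensitivity [16]. Let $\nu$ be its spectral measure for the random vector $A$. Then

$$I\,c(0,t)=\int e^{-kt}d\nu(k),\qquad S(\Omega)=\int\frac{2k}{k^2+\Omega^2}\,d\nu(k). \tag{25}$$

The first moment of $\nu$ is $\frac12\sum_e\mathbb E\|(R-R')\delta_0\|^2$. Now $R-R'=\Delta R'b_eb_e^TR$ and $R^T=R$. Translation invariance turns the sum over bonds into a sum over source positions, so

$$\int k\,d\nu=\frac d2\,\mathbb E\big[\Delta^2\|Rb_e\|^2\|R'b_e\|^2\big]. \tag{26}$$

This is finite and positive. At every $\omega$ and $\beta>0$, therefore, $\Omega^2S(\Omega)$ increases to a finite limit, and the exponent of the tail is exactly 2.

### 6.1 Extended frequencies

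Let $\mathbb E'$ average over the new value of the spring only. Summing (11) over bonds gives the exact identity

$$NG=GM_zG,\qquad M_z=\sum_em_e(z)\,b_eb_e^T,\qquad m_e(z)=\mathbb E'\frac{\Delta}{1+\Delta F_{ee}(z)}. \tag{27}$$

The coefficients satisfy

$$|m_e|\le\frac1{\operatorname{Im}F_{ee}},\qquad |m_e|^2\operatorname{Im}F_{ee}\le\mathbb E'[\Delta^2\operatorname{Im}F'_{ee}]\le\pi wK_{max}^2. \tag{28}$$

The first bound follows from $|1+\Delta F_{ee}|\ge|\Delta|\operatorname{Im}F_{ee}$, and the second from Jensen's inequality and (13). The first shows that $M_z$ is bounded at fixed $z$, so the sum over bonds converges and $G\delta_0$ lies in the domain of $N$. It also shows that $m_e(z)\to m_e^0=m_e(\lambda+i0)$ almost surely.

I would like to apply (21) to $M_z$, but $M_z$ depends on $z$ and need not stay bounded. The following estimate allows a truncation. Let $M=\sum_ep_eb_eb_e^T$, with bounded coefficients that are covariant under translations and permutations of the axes. Then

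$$\varepsilon^3\|GMG\|_2^2=\varepsilon d\sum_f\mathbb E\big[\bar p_ep_f(\operatorname{Im}F_{ef})^2\big]\le4d^2\,\mathbb E\big[|p_e|^2\operatorname{Im}F_{ee}\big]. \tag{29}$$

Here I used $2|p_ep_f|\le|p_e|^2+|p_f|^2$, translation invariance, and

$$\sum_f(\operatorname{Im}F_{ef})^2\le\|B\|\,\|(\operatorname{Im}G)b_e\|^2\le(4d/\varepsilon)\operatorname{Im}F_{ee}.$$

Let $m_e^\ell$ equal $m_e^0$ when $|m_e^0|\le\ell$, and zero otherwise. Take $p_e=m_e(z)-m_e^\ell$ in (29). By (16) and (28), the quantity averaged on the right is uniformly integrable. As $z\to\lambda$, its mean tends to

$$\pi\,\mathbb E\big[|m_e^0|^2\rho_{ee};\ |m_e^0|>\ell\big],$$

which vanishes as $\ell\to\infty$.

Equation (21) applies to the truncated matrix, with $m=d\,\mathbb E[m_e^\ell\rho_{ee}]/n$. Also $\|G^2\|_2=O(\varepsilon^{-3/2})$. Letting first $z\to\lambda$ and then $\ell\to\infty$, I find

$$\|NG-mG^2\|_2=o(\varepsilon^{-3/2}),\qquad m=\frac dn\,\mathbb E[m_e^0\rho_{ee}]=\frac{d}{\pi n}\,\mathbb E\big[e^{-i\theta}\sin\theta\big]. \tag{30}$$

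The last step uses $\Delta\operatorname{Im}F_{ee}=|1+\Delta F_{ee}|\sin\theta$. This expression for $m$ has the form of Foldy's self-energy for dilute scatterers [17], with the full disordered lattice as the background.

Exchanging the old and new springs preserves their joint distribution. It replaces $1+\Delta F_{ee}$ by its reciprocal, and so $\theta$ by $-\theta$. The real part of $m$ therefore vanishes, and $m=-i\kappa$.

Since $\partial_zG=G^2$,

$$\frac{d}{ds}\Big[e^{-(t-s)N}G(z+i\kappa s)\Big]=e^{-(t-s)N}\big(NG+i\kappa G^2\big)(z+i\kappa s).$$

The semigroup is a contraction for $\|\cdot\|_2$, so by (30) the right side is $o(\varepsilon^{-3/2})$ for $0\le s\le t=O(\varepsilon)$. Integrating over $s$ and using (24) gives the central estimate,

$$\big\|e^{-tN}R(\omega_1)-G\big(\omega_1^2+i\omega\Gamma+i\kappa t\big)\big\|_2=o(\beta^{-1/2}). \tag{31}$$

To obtain (7), put $z_0=\omega^2+i\omega\Gamma$ and $z_1=\omega_1^2+i\omega\Gamma+i\kappa t$. Up to errors $o(1/\beta)$,

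$$\sum_xC_x=\tau\big(G(z_0)^*G(z_1)\big)=\frac{\tau(G(z_1))-\overline{\tau(G(z_0))}}{z_1-\bar z_0}=\frac{2\pi n}{2\omega\Gamma+\kappa t-2i\omega\,\delta\omega}.$$

This proves (7) and the formula for $I$.

For (8), note that $C_x(0,t)=\mathbb E|e^{-tN/2}A_x|^2$. By (31) and (24), both $e^{-tN/2}R$ and the response with damping $\beta(1+t/t_c)$ lie within $o(\beta^{-1/2})$ of $G(z_0+i\kappa t/2)$. The Schwarz inequality gives (8).

For (9), the function $1/(1+t/t_c)$ is the Laplace transform of an exponential distribution. By the continuity theorem for Laplace transforms, the distribution of $y=kt_c$ under $\nu/I$ converges to $e^{-y}dy$. Inserting this in (25) gives (9).

It remains to bound $t_c$. Fix all springs but $K_e$, and write $F=1/(K_e-\zeta)$ at $\lambda+i0$. Put $q=\operatorname{Im}\zeta$, $F_0=\mathbb E_eF$ and $U=\mathbb E_e|F-F_0|^2$. Then $\operatorname{Im}F=q|F|^2$ and $\sin^2\theta=q^2|F-F'|^2$. The imaginary part of the identity $\mathbb E_e[\overline{(F-F_0)}(K_e-\zeta)F]=0$ gives

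$$qU\le\sigma|F_0|\sqrt U\le\tfrac12\sigma\,\mathbb E_e|F|^2 .$$

Hence $\mathbb E_e\mathbb E'\sin^2\theta=2q^2U\le\sigma\,\mathbb E_e\operatorname{Im}F$. Averaging gives $\kappa\le\sigma\gamma$, which is $t_c\ge2\omega\beta/\sigma$. This completes Result I.

### 6.2 Non-extended frequencies

Now take $z=\lambda+i\beta$, and put $g_e=\sqrt\beta\,\|Gb_e\|=(\operatorname{Im}F_{ee})^{1/2}$. At a non-extended frequency $g_e\to0$ almost surely.

By (11), $\Delta^2g_e^2g_e'^2=\sin^2\arg(1+\Delta F_{ee})\le1$. Dominated convergence and the comparison of $R$ with $G$ in section 5 show that (26) is $o(\beta^{-2})$. Since $1-e^{-kt}\le kt$ and $I$ is of order $1/\beta$,

$$0\le1-c(0,t)\le t\cdot o(1/\beta).$$

This is the first half of Result II.

For the second half, fix $t>0$ and let a tilde denote the network $K(t)$. By the Schwarz inequality, (23) and (14), it suffices to show that $\mathbb E[g_{e_1}\tilde g_{e_2}]\to0$ for any two bonds $e_1,e_2$. The product tends to zero almost surely, so only rare resonances need to be controlled.

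Fix a finite set $\Lambda$ of bonds and a number $s>0$. With the notation (12), let $\mathcal A_e$ be the event that $|r_f|\ge s$ and $\sqrt\beta\|v_f\|\le1$ for all $f\in\Lambda$. On this event,

$$g_e\le(1+g_f)/s\qquad(f\in\Lambda). \tag{32}$$

Each $r_f$ has a nonzero limit, and $\sqrt\beta\|v_f\|\le g_f+|r_f|g_e\to0$. So the probability $p_e$ that $\mathcal A_e$ fails tends to zero as first $\beta\to0$ and then $s\to0$. The event does not involve $K_e$, and therefore (13) gives $\mathbb E[g_e^2;\mathcal A_e^c]\le\pi wp_e$.

Consider the cases where $\mathcal A_{e_1}$ fails, where $\tilde{\mathcal A}_{e_2}$ fails, or where no bond of $\Lambda$ is redrawn. Each of $K(0)$ and $K(t)$ is separately independent of the set of redrawn bonds. By the Schwarz inequality, these cases contribute to $\mathbb E[g_{e_1}\tilde g_{e_2}]$ at most

$$\pi w\big(\sqrt{p_{e_1}}+\sqrt{p_{e_2}}+e^{-t|\Lambda|}\big). \tag{33}$$

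In the remaining cases some $f\in\Lambda$ is redrawn, and (32) gives $g_{e_1}\tilde g_{e_2}\le(1+g_f)(1+\tilde g_f)/s^2$. Given that $f$ is redrawn, and given all other springs at both times, the two factors are independent. By (13) their product has a second moment bounded uniformly in $\beta$. This contribution therefore vanishes as $\beta\to0$, by uniform integrability.

Letting $s\to0$ and then $|\Lambda|\to\infty$ in (33) completes Result II.

## 7. Conclusions and Discussion

At extended frequencies, Eq. (7) describes the response curve and its drift with one function. Its two parameters are determined by the density of states and the statistics of a single contact.

The spectrum (9) behaves as $2\ln(1/s)$ for small $s$ and as $2/s^2$ for large $s$, where its local exponent is $2-12/s^2+O(s^{-4})$. An exponent slightly below 2 over a finite range, as found in [2], is thus natural. The representation (25) holds for any observable, so this relaxation rule cannot produce the experimental exponents above 2 quoted there.

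Two further consequences follow. First, $\sum_x|\mathbb EA_x|^2\le I\,c(0,t)$ for every $t$. Results I and II therefore show that, at almost every frequency with $n>0$, the sample-specific part of the response carries all the intensity in the limit. Second, the drift distinguishes the two kinds of frequency, since the correlation time is of order $\beta$ exactly when the frequency is extended.

The proofs also apply to a uniform lattice whose beads are tied to fixed supports by damped random springs. One takes $b_e=\delta_x$ and $B=1$, and replaces the factor $d$ in (6) by 1. Equation (14) is then unnecessary, and $F_{xy}\not\equiv0$ because $H^j(x,y)\ne0$ when $j$ is the lattice distance from $x$ to $y$.

This variant is the Anderson model. Section 4.4, with $H$ in place of $D$, gives an antisymmetric conserved quantity $V_\infty$, which must vanish. Hence

$$\mathbb E\sum_x|x|^2\,|e^{-iHT}(x,0)|^2=o(T^2)$$

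in every dimension, for every bounded, compactly supported single-site density. This extends the conclusion of [11] to all spectral types for this model. It is weaker than the diffusion reported in [10] where that result applies, but it covers all energies and all strengths of disorder.

There are several limits to these results.

- They concern an infinite lattice with a point source, whereas [2] drives one wall of a finite box. No rate of convergence is obtained.
- They describe second moments of the complex amplitude. The error in (8) is small in the sum over detectors, and need not be small at a given detector.
- I have not determined which frequencies are extended. For springs between beads, they are expected in $d\ge3$ and not in $d\le2$, so Results II and III should be the relevant ones for a planar lattice. For springs to supports, the second preprint in [9] reports an interval of absolutely continuous spectrum for $d\ge3$ and a sufficiently narrow uniform distribution. Result I applies there, although none of the proofs above relies on that preprint.

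Finally, the springs here are independent, while those of a real pack are correlated by force balance. Extending the argument of section 4.1 to local rearrangements that preserve this balance is the natural next step.

## References

[1] C.-h. Liu and S. R. Nagel, Phys. Rev. Lett. **68**, 2301 (1992).

[2] M. Leibig, *A Model for the Propagation of Sound in Granular Materials*, arXiv:cond-mat/9301032.

[3] X. Jia, C. Caroli and B. Velický, Phys. Rev. Lett. **82**, 1863 (1999); E. Somfai et al., Phys. Rev. E **72**, 021301 (2005); C. Kawamura et al., arXiv:2608.28157.

[4] R. L. Weaver, J. Acoust. Soc. Am. **71**, 1608 (1982); O. I. Lobkis and R. L. Weaver, ibid. **110**, 3011 (2001).

[5] T. Ericson, Phys. Rev. Lett. **5**, 430 (1960); M. R. Schroeder, J. Acoust. Soc. Am. **34**, 1819 (1962).

[6] G. Maret and P. E. Wolf, Z. Phys. B **65**, 409 (1987); D. J. Pine, D. A. Weitz, P. M. Chaikin and E. Herbolzheimer, Phys. Rev. Lett. **60**, 1134 (1988). For sensitivity to individual scatterers, see S. Feng and D. Sornette, J. Acoust. Soc. Am. **90**, 1742 (1991).

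[7] J. Lukkarinen and H. Spohn, Arch. Ration. Mech. Anal. **183**, 93 (2007); G. Bal and L. Ryzhik, Discrete Contin. Dyn. Syst. **12**, 793 (2005).

[8] L. Erdős, M. Salmhofer and H.-T. Yau, Ann. Henri Poincaré **8**, 621 (2007); A. Black, R. Drogin and F. Hernández, arXiv:2506.06468; F. Yang and J. Yin, arXiv:2612.36895.

[9] OpenAI, *Pure-Point Spectrum for the Two-Dimensional Anderson Model at Every Positive Disorder* and *Absolutely Continuous Spectrum for Weak-Disorder Anderson Models in Dimensions at Least Three*, preprints, github.com/openai/math (2026).

[10] *Quantum diffusion at fixed weak disorder in the three-dimensional Anderson model*, arXiv:2612.44282.

[11] B. Simon, Commun. Math. Phys. **134**, 209 (1990).

[12] B. Simon and T. Wolff, Commun. Pure Appl. Math. **39**, 75 (1986); M. Aizenman and S. Warzel, *Random Operators*, AMS, Providence, 2015.

[13] A. S. Kechris, *Classical Descriptive Set Theory*, Springer, New York, 1995, Theorems 18.1 and 21.10.

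[14] V. Jakšić and Y. Last, Invent. Math. **141**, 561 (2000); Duke Math. J. **133**, 185 (2006).

[15] A. G. Poltoratski, St. Petersburg Math. J. **5**, 389 (1994); V. Jakšić and Y. Last, J. Funct. Anal. **215**, 103 (2004).

[16] I. Benjamini, G. Kalai and O. Schramm, Publ. Math. IHÉS **90**, 5 (1999).

[17] L. L. Foldy, Phys. Rev. **67**, 107 (1945).
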